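\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}

\title[Fibers of general projections of singular varieties]{A regularity bound for fibers of general projections of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N05, 14B05, 13B22}
\keywords{General projection, Castelnuovo--Mumford regularity, Du Bois singularity, Loewy length, log discrepancy, secant line}

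\begin{document}

\begin{abstract}
We bound the Castelnuovo--Mumford regularity of all fibers of a general projection of a singular variety, in every dimension. Let $X\subseteq\PP^r$ be a projective variety of dimension $n$, and let $\pi\colon X\to\PP^{n+c}$ be a general projection with $c\ge1$. We prove that if $X$ has Du Bois singularities, then every fiber of $\pi$ is $(n+1)$-regular. This is optimal for all $n\ge2$ and all $c$, and it extends Ran's (dimension$+2$)-secant lemma to Du Bois varieties. For arbitrary hypersurface singularities we obtain the bound $n/c+1$, which Beheshti and Eisenbud conjectured for smooth varieties. Both results come from an inequality for the log discrepancies of valuations centered on a fiber.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties in this paper are complex and irreducible. Let $X\subseteq\PP^r$ be a projective variety of dimension $n\ge1$, and let $0\le c<r-n$. A general linear subspace $\Lambda$ of codimension $n+c+1$ misses $X$ and defines a \emph{general projection}
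$$
\pi\colon X\longrightarrow\PP^{n+c}.
$$
Its fibers are the finite schemes $Z=X\cap L$, where $L$ is a linear subspace containing $\Lambda$ as a hyperplane. Such a scheme is \emph{$d$-regular} if the forms of degree $d-1$ surject onto $H^0(\sO_Z(d-1))$, and $\reg(Z)$ is the least such $d$.

It is a classical problem to determine how complicated the worst fiber of $\pi$ can be. Suppose that $X$ is smooth and $c\ge1$. By Mather \cite{M}, a fiber has at most $n/c+1$ points. Ran's (dimension$+2$)-secant lemma \cite{R} says that the $(n+2)$-secant lines of $X$ sweep out a set of dimension at most $n+1$, and Gruson--Peskine \cite{GP} described the multiple loci of a projection from a general point. On the other hand, Lazarsfeld \cite[7.2.17]{L} observed that the fibers can be far longer than $n+1$ when $n$ is large. This led Beheshti--Eisenbud \cite[Conjecture 1.3]{BE} to replace length by regularity and to conjecture that
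$$
\reg(Z)\le n/c+1 .
$$

Much less is known when $X$ is singular. Mather's theorem has a version for the smooth locus \cite{ABO}, but a fiber through a bad singular point can have arbitrarily large regularity. Niu \cite{N} bounded the regularity of the fibers for surfaces with mild singularities. For normal threefolds and $c=1$, Niu--Park \cite[Theorem 4.3]{NP} proved that the fibers are $4$-regular if the singularities are rational, and $5$-regular if they are Cohen--Macaulay and Du Bois. Their argument sorts the fibers into types, using the fact that the singular locus has dimension at most one. We know of no earlier bound that allows a singular locus of arbitrary dimension.

Our first theorem solves the problem for Du Bois varieties, a class that contains all varieties with rational or log canonical singularities (see \cite[Chapter 6]{K}). We do not assume that $X$ is normal or Cohen--Macaulay.

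\begin{theorem}\label{main}
Let $X\subseteq\PP^r$ be a projective variety of dimension $n$ with Du Bois singularities, and let $c\ge1$. Then every fiber $Z$ of a general projection $X\to\PP^{n+c}$ satisfies
$$
\reg(Z)\le n+1.
$$
If $Z$ contains a singular point at which $X$ has a rational singularity, then $\reg(Z)\le n$.
\end{theorem}

Both bounds are attained for every $n\ge2$ and every $c\ge1$, and the theorem is false for general normal Cohen--Macaulay varieties (Example \ref{cones}). Thus the bound $n/c+1$ holds for all Du Bois varieties when $c=1$, while for $c\ge2$ and $n\ge3$ it already fails for rational singularities. These examples have local embedding dimension $n+c+1$. Our second theorem shows that below this value no other condition on the singularities is needed.

\begin{theorem}\label{main2}
Let $X\subseteq\PP^r$ be a projective variety of dimension $n$ whose Zariski tangent spaces have dimension at most $n+h$, where $1\le h\le c$. Then every fiber $Z$ of a general projection $X\to\PP^{n+c}$ satisfies
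$$
\reg(Z)\le \frac{n}{c-h+1}+1.
$$
\end{theorem}

The case $h=1$ gives the Beheshti--Eisenbud bound for all varieties with at worst hypersurface singularities. We do not claim that the bound is optimal for $h\ge2$.

Theorem \ref{main} has the following consequences. The link between fibers and powers of ideals used in the second part is due to Eisenbud--Harris \cite{EH}.

\begin{corollary}\label{cor}
Let $X\subseteq\PP^r$ be a projective variety of dimension $n$ with Du Bois singularities.
\begin{enumerate}
\item The lines that meet $X$ in a scheme of length at least $n+2$ sweep out a set of dimension at most $n+1$.
\item Let $\m$ be the irrelevant ideal of the homogeneous coordinate ring of $X$, and let $\mathfrak b$ be generated by $n+2$ general linear forms. Then $\m^{t+n}\subseteq\mathfrak b^t$ for $t\gg0$.
\end{enumerate}
\end{corollary}

As in \cite{N, NP}, we control the regularity of a fiber by the \emph{Loewy lengths} of its local rings, and as in \cite{NP} we estimate these through a reduction and a theorem of \emph{Brian\c{c}on--Skoda type}. In high dimension the ideal of a fiber need not be a reduction of the maximal ideal, and one fiber may pass through many singular points. We handle both difficulties with valuations. A large Loewy length at a Du Bois point is detected by a divisorial valuation whose log discrepancy is small compared with the order of the ideal of $L$ (Proposition \ref{dubois}). The main new ingredient is a bound for the total contribution of such valuations along one fiber.

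To state it, fix a countable algebraically closed subfield $k\subseteq\C$ over which $X$ is defined. We call $\Lambda$ \emph{$k$-generic} if it is cut out by linear forms whose coefficients are algebraically independent over $k$. A \emph{$k$-model} $(Y,E)$ consists of a smooth projective variety $Y$, a reduced simple normal crossing divisor $E$ on $Y$, and a morphism $Y\to\PP^r$ whose image contains $X$, all defined over $k$. A \emph{valuation of $Y$ at $p\in\PP^r$} is a valuation $v=\ord_G$, where $\nu\colon Y'\to Y$ is a proper birational morphism from a smooth variety and $G\subseteq Y'$ is a prime divisor mapping to $p$. Its \emph{log discrepancy} $A_{Y,E}(v)$ is the coefficient of $G$ in $K_{Y'}+G-\nu^*(K_Y+E)$. Finally, let $\overline Z\subseteq Z$ be the subscheme defined by the integral closure of the ideal of $Z$ in $\sO_X$.

\begin{theorem}\label{valuative}
Let $X\subseteq\PP^r$ be any projective variety of dimension $n$ defined over $k$, let $c\ge0$, and let $Z=X\cap L$ be a fiber of the projection $X\to\PP^{n+c}$ from a $k$-generic center. Let $p_1,\dots,p_s$ be distinct points of $Z$. For each $j$, let $(Y_j,E_j)$ be a $k$-model and $v_j$ a valuation of $Y_j$ at $p_j$. Then
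$$
c\cdot\length(\overline Z)+\sum_{j=1}^s\left\lceil\frac{n\,v_j(I_L)-A_{Y_j,E_j}(v_j)}{v_j(\m_{p_j})}\right\rceil\le n+c .
$$
\end{theorem}

Since $Y_j$ need not map into $X$, we may use an embedded resolution of $X$. This is how the Du Bois condition enters without any assumption on depth.

\medskip

Section \ref{valsec} contains the proof of Theorem \ref{valuative}. In Section \ref{localsec} we construct the valuations that detect Loewy length. Section \ref{fibersec} combines the two to bound the Loewy lengths along a fiber. In Section \ref{proofsec} we deduce Theorems \ref{main} and \ref{main2} and Corollary \ref{cor}, and we give the extremal examples.

\section{Log Discrepancies along a Fiber}\label{valsec}

\noindent In this section we prove Theorem \ref{valuative}. Put $m=n+c$, and write $\Lambda=\{l_0=\dots=l_m=0\}$, where the coefficients of the $l_i$ are algebraically independent over $k$. After renumbering the $l_i$, we have
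$$
L=\{l_1-a_1l_0=\dots=l_m-a_ml_0=0\}\quad\text{for some } a_i\in\C .
$$
Let $S$ be the coordinate ring of the affine space $\{l_0\ne0\}$, which contains $Z$. Put $f_i=l_i/l_0-a_i\in S$ and $I=(f_1,\dots,f_m)$.

Let $(Y,E)$ be a $k$-model of dimension $d$, let $K=\C(Y)$, and let $K_0\subseteq K$ be the field of rational functions defined over $k$. Let $v=\ord_G$ be a valuation of $Y$ at a point of $Z$. Its valuation ring $\sO_v$ is an $S$-algebra, and $0<v(I)<\infty$. We use two $\sO_v$-lattices in $\Der_\C(K)$. The first is
$$
T_v=\{\xi \mid v(\xi g)\ge v(g)\text{ for all }g\in K\},
$$
which is dual to $\Omega_v:=\Omega^1_{Y'}(\log G)\otimes\sO_v$. The second is the pull-back $\Theta_v$ of $T_Y(-\log E)$. Near the center of $v$, the sheaf $\Omega^1_Y(\log E)$ has a basis $dg_1/g_1,\dots,dg_d/g_d$ with $g_i\in K_0$. Indeed, in local coordinates $y_i$ defined over $k$, one takes $g_i=y_i$ for the components of $E$ and $g_i=1+y_i$ otherwise, and such charts cover $Y$. Hence
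\begin{equation}\label{theta}
\Theta_v=\{\xi\mid \xi(g_i)/g_i\in\sO_v\text{ for }1\le i\le d\}.
\end{equation}
In particular $T_v\subseteq\Theta_v$, and taking determinants gives
\begin{equation}\label{index}
\length(\Theta_v/T_v)=A_{Y,E}(v).
\end{equation}
Write $df(\xi)=(\xi f_1,\dots,\xi f_m)$, and define an $\sO_v$-module of finite length by
$$
N_v=\sO_v^{\,m}\big/\big(df(\Theta_v)+I\sO_v^{\,m}\big).
$$

The next proposition is the only place where the genericity of $\Lambda$ is essential. Its last step, which passes from linear functions to all functions, goes back to Mather \cite{M}; see also \cite[Section 3]{BE}.

\begin{proposition}\label{small}
Let $\mathcal V$ be a finite set of valuations as above, possibly of different $k$-models. Then the image $Q$ of $S^m\to\bigoplus_{v\in\mathcal V}N_v$ has dimension at most $m$ over $\C$.
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_m$ be arbitrary linear forms. The coefficients of the $l_i$ are part of a transcendence basis of $\C$ over $k$. So there is a $k$-derivation $\delta\colon\C\to\C$ which, applied to coefficients, satisfies $\delta l_0=0$ and $\delta l_i=u_i$ for $1\le i\le m$.

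Fix $v\in\mathcal V$. We extend $\delta$ to $K$ in two ways. As $K$ is the fraction field of $K_0\otimes_k\C$, there is an extension $\delta_0$ vanishing on $K_0$. It satisfies
$$
\delta_0f_i=u_i/l_0-\delta(a_i).
$$
Next choose an affine open set $W\subseteq Y'$ meeting $G$ and an \'etale morphism $(z_1,\dots,z_d)\colon W\to\mathbb A^d$ such that $z_1$ defines $G\cap W$. The derivation of $\C[z_1,\dots,z_d]$ that acts by $\delta$ on coefficients extends to $\sO(W)$ by \'etaleness, and hence to a derivation $\delta_1$ of $K$. It preserves $\sO_v$ and kills the uniformizer $z_1$. Therefore
\begin{equation}\label{logder}
v(\delta_1g)\ge v(g)\quad\text{for all }g\in K.
\end{equation}

The difference $\xi=\delta_1-\delta_0$ is $\C$-linear and agrees with $\delta_1$ on $K_0$. Thus $\xi\in\Theta_v$ by \eqref{theta} and \eqref{logder}. Moreover $\delta_1f_i\in I\sO_v$ by \eqref{logder}. It follows that
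$$
\big(u_i/l_0-\delta(a_i)\big)_{i}=(\delta_1f_i)_i-df(\xi)
$$
is zero in $N_v$. The constants $\delta(a_i)$ do not depend on $v$. Hence the image of $(u_i/l_0)_i$ in $Q$ lies in the image $Q_0$ of $\C^m$. Since the $u_i$ were arbitrary, $Q_0$ is stable under multiplication by every function $u/l_0$ with $u$ linear. These functions generate $S$, so $Q_0=Q$.
\end{proof}

We compare dimensions over $\C$ with lengths over $\sO_v$ as follows.

\begin{lemma}\label{count}
Let $N$ be an $\sO_v$-module and let $0\ne x\in\sO_v$. Suppose that $N$ is generated by a finite-dimensional $\C$-subspace $V$ such that $xV\subseteq V$ and $x$ is nilpotent on $V$. Then $\length(N)\le v(x)\dim V$.
\end{lemma}

\begin{proof}
Choose a complete flag $(V_i)$ in $V$ with $xV_i\subseteq V_{i-1}$. Each quotient $\sO_vV_i/\sO_vV_{i-1}$ is cyclic and killed by $x$, so its length is at most $v(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{valuative}]
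An invertible $\C$-linear change of $f_1,\dots,f_m$ does not affect $\dim Q$. After a general such change, $(f_1,\dots,f_n)$ is a reduction of $I\sO_{X,p}$ for every $p\in Z$ (see \cite[Theorem 8.6.6]{HS}).

Let $\mathcal V$ consist of $v_1,\dots,v_s$ together with the Rees valuations of the ideal of $Z$ in $X$, that is, the valuations given by the components of the exceptional divisor of its normalized blow-up. We regard the latter as valuations of the $k$-model $(\widetilde X,0)$, where $\widetilde X$ is a resolution of $X$. Let $N_v'$ be the quotient of $N_v$ obtained by forgetting the last $c$ coordinates. Let $Q'$ be the image of $S^n$ in $\bigoplus N_v'$, and let $Q''$ be the image of $0\oplus S^c$ in $Q$. The surjection $Q\to Q'$ kills $Q''$, so Proposition \ref{small} gives
\begin{equation}\label{sum}
\dim Q'+\dim Q''\le n+c.
\end{equation}

We first estimate $Q'$. Let $Q_j'$ be its image in $N'_{v_j}$. This module is killed by a power of $\m_{p_j}$, so $Q'$ surjects onto $\bigoplus_jQ'_j$ by the Chinese remainder theorem. Since $df(T_{v_j})\subseteq I\sO_{v_j}^{\,m}$, it follows from \eqref{index} that
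$$
\length(N'_{v_j})\ge n\,v_j(I)-A_{Y_j,E_j}(v_j).
$$
Apply Lemma \ref{count} to $Q_j'\subseteq N'_{v_j}$ and an element $x\in\m_{p_j}$ of least value. We get
\begin{equation}\label{first}
\dim Q'\ge\sum_{j=1}^s\left\lceil\frac{n\,v_j(I)-A_{Y_j,E_j}(v_j)}{v_j(\m_{p_j})}\right\rceil .
\end{equation}

We now estimate $Q''$. Let $w=\ord_G$ be a Rees valuation. Because $(f_1,\dots,f_n)$ is a reduction, $(f_1:\dots:f_n)$ defines a finite surjective morphism $G\to\PP^{n-1}$, where $G$ is taken on the normalized blow-up. So $w(f_i)=w(I)$ for $i\le n$, and the residues of $f_2/f_1,\dots,f_n/f_1$ form a transcendence basis of $\C(G)$. The form $df_1/f_1$ has nonzero residue along $G$. Hence $df_1/f_1,\dots,df_n/f_n$ is a basis of $\Omega_w$.

Suppose that $b=(b_1,\dots,b_c)\in S^c$ and that $(0,b)$ is zero in $N_w$. Then $(0,b)\equiv df(\xi)$ modulo $I\sO_w^{\,m}$ for some $\xi$. The first $n$ coordinates show that $\xi(f_i)/f_i\in\sO_w$ for $i\le n$, so $\xi\in T_w$. The last $c$ coordinates then show that $w(b_i)\ge w(I)$ for all $i$. If this holds for every Rees valuation $w$, then every $b_i$ vanishes on $\overline Z$. Therefore $Q''$ surjects onto $H^0(\sO_{\overline Z})^{c}$, and $\dim Q''\ge c\cdot\length(\overline Z)$. Together with \eqref{sum} and \eqref{first}, this proves the theorem.
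\end{proof}

\section{Loewy Length and Valuations}\label{localsec}

\noindent This section is local, and nothing in it is assumed to be general. The \emph{Loewy length} $ll(B)$ of an Artinian local ring $(B,\m)$ is the largest $i\ge0$ with $\m^i\ne0$. It controls regularity through the following result.

\begin{lemma}[{\cite[Theorem 2.2]{N}}]\label{loewyreg}
A nonempty finite scheme $Z\subseteq\PP^r$ satisfies $\reg(Z)\le\sum_{p\in Z}\big(ll(\sO_{Z,p})+1\big)$.
\end{lemma}

\begin{proof}
Write $\ell_p=ll(\sO_{Z,p})$ and fix $p$. For $p'\ne p$, take a linear form $u_{p'}$ vanishing at $p'$ but not at $p$. The products of $\prod_{p'\ne p}u_{p'}^{\ell_{p'}+1}$ with the forms of degree $\ell_p$ span $\sO_{Z,p}$ and vanish on the rest of $Z$.
\end{proof}

The next lemma is a version with coefficients of the Koszul complex argument of Ma--McDonald--R.G.--Schwede \cite{MMRS}, whose Brian\c{c}on--Skoda theorems extend that of Lipman--Teissier \cite{LT} and cover Du Bois singularities.

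\begin{lemma}\label{koszul}
Let $R$ be a Noetherian ring, let $W$ be proper over $R$, and let $\sigma$ be a section of a coherent sheaf $\mathcal F$ on $W$. Assume that $\sigma\colon R\to\mathbf R\Gamma(W,\mathcal F)$ has a left inverse in the derived category of $R$. Let $J\subseteq R$ be an ideal with $n$ generators, and let $W_1\subseteq W$ be a closed subscheme on which $\mathcal L=J\sO_{W_1}$ is invertible. Let $\mathcal G$ be a coherent sheaf on $W_1$ with a map $\mathcal G\to\mathcal F$. If $g\in R$ and $g\sigma$ lies in the image of
$$
H^0(W_1,\mathcal G\otimes\mathcal L^n)\longrightarrow H^0(W,\mathcal F),
$$
then $g\in J$.
\end{lemma}

\begin{proof}
Let $\Kos$ be the Koszul complex over $R$ on the generators of $J$, placed in degrees $-n,\dots,0$. The surjection $\sO_{W_1}^{\,n}\to\mathcal L$ gives a locally split exact Koszul complex $\mathcal C$ with terms $\mathcal C^{-i}=\bigwedge^i\sO_{W_1}^{\,n}\otimes\mathcal L^{n-i}$. The inclusions $\mathcal L^{n-i}\subseteq\sO_{W_1}$ induce a map of complexes $\mathcal C\otimes\mathcal G\to\Kos\otimes_R\mathcal F$. By assumption, the class of $g\sigma$ in $H^0(\Kos\otimes_R\mathbf R\Gamma(W,\mathcal F))$ comes from the hypercohomology of the exact complex $\mathcal C\otimes\mathcal G$, so it is zero. Applying the left inverse, we find that $g$ is zero in $H^0(\Kos)=R/J$.
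\end{proof}

For the rest of the section, $X\subseteq\PP^r$ is a projective variety of dimension $n$, $L$ is a linear subspace with ideal $I$ such that $Z=X\cap L$ is finite, and $p\in Z$. Put $\ell=ll(\sO_{Z,p})$. We take a small affine neighborhood $U\subseteq\PP^r$ of $p$ containing no other point of $Z$, and put $R=\sO(X\cap U)$. After shrinking $U$, the ideal $IR$ has a reduction $J$ with $n$ generators. We also fix
$$
g\in\m_p^{\ell}\subseteq\sO(U)\quad\text{with nonzero image in }\sO_{Z,p}.
$$
In particular, the image of $g$ in $R$ is not in $J$.

Let $\mu\colon Y\to\PP^r$ be a log resolution of the ideal of $X$ that is an isomorphism outside $X$, and let $E=\mu^{-1}(X)_{\mathrm{red}}$. By Schwede's criterion \cite[Theorem 4.6]{S}, $X$ is Du Bois on an open set if and only if $\sO_X\to\mathbf R\mu_*\sO_E$ is a quasi-isomorphism there. The following is the main result of the section.

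\begin{proposition}\label{dubois}
If $X$ is Du Bois at $p$, then there is a valuation $v$ of $Y$ at $p$ such that
$$
n\,v(I)-A_{Y,E}(v)\ge\ell\,v(\m_p).
$$
\end{proposition}

\begin{proof}
Choose a proper birational morphism $\nu\colon Y'\to Y$ with $Y'$ smooth such that $\m_p\sO_{Y'}$ and $I\sO_{Y'}=\sO_{Y'}(-F)$ are invertible and $\nu^*E+F$ has simple normal crossing support. Put
$$
E'=(\nu^*E)_{\mathrm{red}},\qquad D=K_{Y'}+E'-\nu^*(K_Y+E).
$$
The divisor $D$ is effective, because logarithmic forms pull back to logarithmic forms. Its coefficient along a component of $E'$ is the log discrepancy of that component. Let $\sigma$ be the canonical section of $\sO_{Y'}(D)$. From now on we work over $U$, and we assume that $X\cap U$ is Du Bois.

Put $\mathcal F=\sO_{E'}(D)$. By adjunction, $\mathcal F=\omega_{E'}\otimes\nu^*\omega_E^{-1}$. The trace map $\mathbf R\nu_*\omega_{E'}\to\omega_E$ therefore gives the second arrow in
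$$
\sO_E\stackrel{\sigma}{\longrightarrow}\mathbf R\nu_*\mathcal F\longrightarrow\sO_E .
$$
The composition is the identity at the generic points of $E$, over which $\nu$ is an isomorphism. Since $E$ is reduced, it is the identity everywhere. By Schwede's criterion, $\sigma\colon R\to\mathbf R\Gamma(E',\mathcal F)$ has a left inverse.

The reduced preimage $P$ of $p$ in $Y'$ is a divisor contained in $E'$. Put $E_1=E'-P$, and write $F=F_1+F_2$, where $F_1$ is the part supported on $P$. We claim that $F_2$ does not meet $E_1$. A component of $F_2$ maps into $L$ but not to $p$, so it is not a component of $E'$. If it met a component of $E_1$, then the intersection would have codimension two and would map to $X\cap L\cap U=\{p\}$. It would thus lie in $P$ as well, which contradicts the normal crossing condition. This proves the claim. It follows that $I\sO_{E_1}=\sO_{E_1}(-F_1)$ is invertible. As $J$ is a reduction of $IR$, we obtain
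$$
\mathcal L:=J\sO_{E_1}=\sO_{E_1}(-F_1).
$$
Consider also the subsheaf
$$
\mathcal G:=\sO_{E_1}(D-P)=\sO_{Y'}(D-P)/\sO_{Y'}(D-E')\subseteq\mathcal F .
$$

Suppose that the desired inequality fails for the valuation $v$ of every component of $P$. Since $v(g)\ge\ell\,v(\m_p)$, we then have $v(g)+A_{Y,E}(v)\ge n\,v(I)+1$ for all these $v$. In other words, $g\sigma$ is a section of $\sO_{Y'}(D-P-nF_1)$. Its restriction to $E_1$ is a section of $\mathcal G\otimes\mathcal L^n$ whose image in $\mathcal F$ is $g\sigma|_{E'}$. Lemma \ref{koszul} now gives $g\in J$, a contradiction.
\end{proof}

For rational singularities the boundary is not needed.

\begin{proposition}\label{rational}
Let $\widetilde X\to X$ be a resolution. If $X$ is smooth or has a rational singularity at $p$, then there is a valuation $v$ of $\widetilde X$ at $p$ such that
$$
n\,v(I)-A_{\widetilde X,0}(v)\ge\ell\,v(\m_p).
$$
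\end{proposition}

\begin{proof}
Choose a proper birational morphism $W\to\widetilde X$ with $W$ smooth and $I\sO_W=\sO_W(-F)$ invertible, and put $D=K_{W/\widetilde X}$. Work over a sufficiently small $U$. Then $R\to\mathbf R\Gamma(W,\sO_W(D))$ is an isomorphism, $J\sO_W=\sO_W(-F)$, and $F$ maps to $p$. Apply Lemma \ref{koszul} with $W_1=W$ and $\mathcal G=\mathcal F=\sO_W(D)$. Since $g\notin J$, the divisor $\operatorname{div}(g)+D-nF$ is not effective. So some component of $F$ has a valuation $v$ with $v(g)+A_{\widetilde X,0}(v)-1<n\,v(I)$, which gives the assertion.
\end{proof}

At a smooth point, the same valuation compares the Loewy length with the length of $\overline Z$.

\begin{proposition}\label{smooth}
If $X$ is smooth at $p$, then $\length(\sO_{\overline Z,p})\ge\ell+1$.
\end{proposition}

\begin{proof}
Take $v$ as in Proposition \ref{rational}, for a resolution that is an isomorphism near $p$. Put $t=v(I)$ and $q=v(\m_p)$, and choose $x\in\m_p$ with $v(x)=q$. The ideal $\mathfrak a=\{b\in\sO_{X,p}\mid v(b)\ge t\}$ contains the integral closure of $I\sO_{X,p}$. So it suffices to show that its colength $e$ is at least $\ell+1$.

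Let $N$ be the image of $\Omega^1_X\otimes\sO_v$ in $\Omega_v/I\Omega_v$. By the dual of \eqref{index},
$$
\length(N)\ge nt-A_{\widetilde X,0}(v)\ge\ell q.
$$
Since $dx\in x\Omega_v$, the submodule $\sO_v\,dx\subseteq N$ has length at most $t-q$. The map $d\colon\sO_{X,p}\to N/\sO_v\,dx$ is $\C[x]$-linear, its image generates the target over $\sO_v$, and it vanishes on $\mathfrak a+\C[x]$. The powers $x^i$ with $iq<t$ are linearly independent modulo $\mathfrak a$, so this image has dimension at most $e-t/q$. By Lemma \ref{count},
$$
\ell q\le\length(N)\le(t-q)+q(e-t/q)=q(e-1).\qedhere
$$
\end{proof}

\section{Loewy Lengths of Fibers of a General Projection}\label{fibersec}

\noindent We now combine the two preceding sections. We begin with the passage from $k$-generic centers to general ones. Let $\mathcal T$ be the variety of pairs $\Lambda\subseteq L$ of codimensions $n+c+1$ and $n+c$ with $\Lambda\cap X=\emptyset$, and write $Z=X\cap L$ as before.

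\begin{lemma}\label{constructible}
The function $\length(\overline Z)$ is constructible on $\mathcal T$, and the function $ll(\sO_{Z,p})$ is constructible on the set of triples $(\Lambda,L,p)$ with $p\in Z$.
\end{lemma}

\begin{proof}
The Loewy length is bounded, and it is determined by the numbers $\dim\sO_{Z,p}/\m_p^i$, which are fiber dimensions of coherent sheaves. This proves the second assertion.

For the first, let $T\subseteq\mathcal T$ be an irreducible subvariety. Take a resolution $\mathcal W\to X\times T$ on which the ideal of the universal fiber defines a divisor $\mathcal D$. After shrinking $T$, each $\mathcal W_t\to X$ is a resolution, so that $\length(\overline{Z_t})$ is the rank of $H^0(\sO_{Z_t})\to H^0(\sO_{\mathcal D_t})$. By generic flatness and base change, this rank is constant on a dense open subset of $T$. We conclude by Noetherian induction.
\end{proof}

A fiber has at most $\deg X$ points, and the Du Bois locus and the rational locus of $X$ are open. So in each of the next two theorems, the centers for which some fiber violates the inequality form a constructible set. Since $k$ is countable, a dense constructible set of centers contains a $k$-generic one. It therefore suffices to prove both theorems for $k$-generic $\Lambda$.

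\begin{theorem}\label{fiber}
Let $X\subseteq\PP^r$ be any projective variety of dimension $n$, and let $c\ge0$. For a fiber $Z$ of a general projection $X\to\PP^{n+c}$, let $Z_{\mathrm{DB}}$ be the set of points of $Z$ at which $X$ is Du Bois, and let $\rho(Z)$ be the number of singular points of $X$ in $Z$ that are rational singularities. Then every fiber satisfies
$$
c\cdot\length(\overline Z)+\sum_{p\in Z_{\mathrm{DB}}}ll(\sO_{Z,p})+\rho(Z)\le n+c .
$$
In particular, if $c\ge1$, then $\length(\overline Z)\le n/c+1$ whatever the singularities of $X$.
\end{theorem}

\begin{proof}
We use two $k$-models. One is the embedded resolution $(Y,E)$ of Section \ref{localsec}. The other is a resolution $\widetilde X\to X$ for which the reduced preimage $\widetilde E$ of the singular locus is a simple normal crossing divisor.

Let $p\in Z$ be a singular point that is a rational singularity, and take $v$ as in Proposition \ref{rational}. The center of $v$ lies on $\widetilde E$, so $A_{\widetilde X,\widetilde E}(v)<A_{\widetilde X,0}(v)$. Hence
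$$
\left\lceil\frac{n\,v(I_L)-A_{\widetilde X,\widetilde E}(v)}{v(\m_p)}\right\rceil\ge ll(\sO_{Z,p})+1.
$$
At every other point $p\in Z_{\mathrm{DB}}$, Proposition \ref{dubois} gives a valuation of $Y$ for which the corresponding term is at least $ll(\sO_{Z,p})$. Now apply Theorem \ref{valuative} to these valuations.
\end{proof}

When the embedding dimension is small, we apply Theorem \ref{valuative} to a larger variety that is smooth along the fiber.

\begin{theorem}\label{fiber2}
Under the assumptions of Theorem \ref{main2}, every fiber $Z$ satisfies
$$
\sum_{p\in Z}\big((c-h+1)\,ll(\sO_{Z,p})+c\big)\le n+c .
$$
\end{theorem}

\begin{proof}
Let $\Lambda$ be $k$-generic, and fix a nonempty fiber $Z=X\cap L$. Consider $(r-n-h)$-tuples of forms of a fixed large degree in the ideal of $X$. By the assumption on tangent spaces, the tuples with independent differentials at all points of $Z$ form a nonempty open set. This set contains a tuple defined over $k$, because such tuples are Zariski dense. Let $M$ be an irreducible component of its zero locus that contains $X$. Then $M$ is defined over $k$, has dimension $n+h\le n+c$, and is smooth at the points of $Z$. In particular $\Lambda\cap M=\emptyset$, and $Z'=M\cap L$ is a fiber of the projection of $M$ from $\Lambda$.

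Fix $p\in Z$ and put $\ell_p=ll(\sO_{Z',p})$, so that $\ell_p\ge ll(\sO_{Z,p})$. Proposition \ref{rational}, applied to $M$, gives a valuation $v$ at $p$ with
$$
(n+h)\,v(I_L)-A_M(v)\ge\ell_p\,v(\m_p),
$$
where $A_M$ is the log discrepancy over the smooth locus of $M$ with no boundary. Let $V\subseteq X$ be the smallest closed subvariety defined over $k$ that contains $p$. It is smooth at $p$, because its singular locus is defined over $k$. Its codimension $e$ in $M$ is at least $h$. Choose a $k$-model $(Y,E)$ which, over a neighborhood of $p$, is the blow-up of $M$ along $V$ with its exceptional divisor. Then
$$
A_{Y,E}(v)=A_M(v)-e\,v(I_V)\le A_M(v)-h\,v(\m_p).
$$
Theorem \ref{valuative}, applied to $M$ with $c-h$ in place of $c$, now gives
$$
(c-h)\length(\overline{Z'})+\sum_{p\in Z}(\ell_p+h)\le n+c .
$$
By Proposition \ref{smooth} we have $\length(\overline{Z'})\ge\sum_{p\in Z}(\ell_p+1)$, and the theorem follows.
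\end{proof}

\section{Regularity Bounds and Extremal Examples}\label{proofsec}

\noindent In this last section we prove the results announced in the introduction, and we show that Theorem \ref{main} is optimal.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be a fiber with $s\ge1$ points. Then $\length(\overline Z)\ge s$, so Lemma \ref{loewyreg} and Theorem \ref{fiber} give
$$
\reg(Z)\le s+\big(n+c-cs-\rho(Z)\big)=n+1-(c-1)(s-1)-\rho(Z).
$$
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $b=c-h+1$, so that $1\le b\le c$. For a fiber $Z$ with $s\ge1$ points, Lemma \ref{loewyreg} and Theorem \ref{fiber2} give
$$
\reg(Z)\le s+\frac{n-c(s-1)}{b}\le\frac nb+1.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both statements are clear if $r\le n+1$. Otherwise, let $\pi\colon X\to\PP^{n+1}$ be the projection from a general center $\Lambda$.

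(1) If the lines in question swept out a set of dimension at least $n+2$, then $\Lambda$ would meet one of them, say $l$. Since $\Lambda\cap X=\emptyset$, the line $l$ lies neither in $\Lambda$ nor in $X$. Hence $l\cap X$ is a finite subscheme of a fiber of $\pi$. A collinear scheme of length at least $n+2$ does not impose independent conditions on forms of degree $n$. This contradicts Theorem \ref{main}.

(2) Let $\mathfrak b$ be generated by the forms defining $\pi$. Since $\pi$ is finite, Theorem \ref{main} and Nakayama's lemma show that
$$
H^0(\PP^r,\sO_{\PP^r}(n))\otimes\sO_{\PP^{n+1}}\longrightarrow\pi_*\sO_X(n)
$$
is surjective. After twisting by $\sO_{\PP^{n+1}}(t)$ with $t\gg0$, it is surjective on global sections. Thus every form of degree $t+n$ on $X$ lies in $\mathfrak b^t$.
\end{proof}

\begin{example}\label{cones}
Fix $n\ge2$, $c\ge1$ and $t\ge2$. Let $R$ be the quotient of a polynomial ring in $n+c+1$ variables by the maximal minors of a general $t\times(t+c)$ matrix of linear forms. By the Eagon--Northcott complex, $R$ is Cohen--Macaulay of dimension $n$, and the top degree of $H^n_\m(R)$ is
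$$
a(R)=t-1-n .
$$
Generic determinantal varieties have rational singularities \cite[Section 6.1]{We}, so by Bertini's theorem the same holds for $B=\operatorname{Proj}R$. Hence $R$ is a normal domain. It has rational singularities if and only if $a(R)<0$, by \cite{F, Wa}. It is Du Bois if and only if $H^i(B,\sO_B(j))=0$ for all $i,j>0$, by \cite[Theorem 2.5]{GK}; here this means $a(R)\le0$.

Let $X\subseteq\PP^{n+c+1}$ be the projective cone over $B$. It is a normal Cohen--Macaulay variety of dimension $n$, singular at its vertex. It has rational singularities exactly when $t\le n$, and Du Bois singularities exactly when $t\le n+1$. The line joining the vertex to a general point meets $X$ in a scheme isomorphic to $\Spec\C[x]/(x^t)$. So a general projection $X\to\PP^{n+c}$ has a fiber $Z$ with
$$
\reg(Z)=t,\qquad ll(\sO_Z)=t-1.
$$
For $t=n+1$ and $t=n$, the two bounds of Theorem \ref{main} are attained, and equality holds in Theorem \ref{fiber}. For $t\ge n+2$, the conclusions of Theorem \ref{main} and Corollary \ref{cor}(1) both fail, since every line through the vertex meets $X$ with multiplicity at least $t$. In this family, therefore, the bound $n+1$ holds precisely for the Du Bois members.
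\end{example}

\end{document}
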